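\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Per}{\mathtt{Per}}
\begin{document}
\title{Markov cell structures for expanding maps\\ without passing to an iterate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:M\to M$ be an expanding map of a closed manifold. A Markov cell structure is a finite cell decomposition of $M$ all of whose skeleta are forward invariant. The constructions of such structures, which go back to Farrell and Jones, require replacing $f$ by a high iterate. The problem is whether the iterate can be dispensed with.

We show that it can, for every expanding map in every dimension. In particular, $f$ has a Markov partition into closed topological balls, and every expanding integer matrix has a periodic self-affine tiling by balls which form a regular cell complex.
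\end{abstract}

\section{Introduction}
This paper is about the shape of Markov partitions. Throughout, $M$ is a closed connected smooth manifold of dimension $d$, and $f:M\to M$ is an \emph{expanding map}: a $C^1$ map with $\|Df(v)\|\ge\lambda\|v\|$ for some Riemannian metric and some $\lambda>1$.

Every expanding map has a Markov partition. For $x\mapsto2x$ on $\mathbb R^d/\mathbb Z^d$ one can use a grid of small cubes, and then every face of every cube is mapped onto a union of faces. For a general expanding integer matrix no such grid is available. The usual constructions give pieces with fractal boundaries, and they do not control the topology of the pieces or of their intersections.

\begin{defi}
A \emph{Markov cell structure} for $f$ is a finite regular CW decomposition of $M$ such that $f$ maps each closed cell homeomorphically onto a subcomplex. Here \emph{regular} means that the characteristic maps are embeddings of closed balls.
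\end{defi}

The skeleta of such a structure are forward invariant, and its closed $d$-cells form a Markov partition. We consider two questions.
\begin{description}
\item[Q1] Does every expanding map itself have a Markov cell structure?
\item[Q2] Does every expanding integer matrix have a periodic self-affine tiling by topological balls, if finitely many prototiles are allowed?
\end{description}
The answer to both is yes.

Markov cell structures were introduced by Farrell and Jones. They constructed them for a high iterate of an expanding map of a surface \cite{FJ79}, and later, in all dimensions, for a high iterate of a diffeomorphism near a hyperbolic set \cite{FJ93}. The need for an iterate is pointed out by Rees \cite{Rees} and by Bonk and Meyer \cite{BM}. As Rees explains, one cannot simply superimpose a structure for $f^n$ and its first $n-1$ preimages, since the result need not be a finite complex. She obtains invariant graphs without iteration for a class of rational maps, and almost all Latt\`es maps are treated in \cite{CFP}. These results are two-dimensional. The analogue of Q1 for branched coverings of the sphere, which we do not treat, is asked in \cite[Problem 2]{BM} and in \cite{CGZ}. For the question of smooth boundaries see \cite{Bowen}, \cite{HdJ}. We know of no earlier general result on Q1 in dimension $d\ge3$.

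\medskip
The main results are the following. They are proved in Section 4.

\medskip\noindent
{\bfseries Theorem \ref{th:main}.} Every expanding map of a closed manifold has a Markov cell structure. The cells can be taken arbitrarily small.

\medskip\noindent
{\bfseries Theorem \ref{th:tile}.} Let $A$ be an integer $d\times d$ matrix whose eigenvalues all have modulus greater than one. Then $\mathbb R^d$ has a locally finite, $\mathbb Z^d$-invariant regular CW decomposition such that $A$ maps each closed cell onto a union of cells.

\medskip
The plan of the proof has a parallel in Kameyama \cite{Kam}, who treats a problem of the same kind for hyperbolic rational maps with Cantor Julia sets. There a high iterate always has a backward invariant disc without critical values, and he produces such a disc for a generic map itself. He makes local deformations in one fundamental annulus and lets the preimages follow. Genericity controls how the deformations interfere. Their total cost is bounded independently of the depth of the annulus, so it can be paid by starting deep enough.

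Our counterpart of the annulus is a region $U$ to which no orbit returns within $n$ steps (Section 3). Whenever the walls of a partition pass through $U$, they are moved into the walls of a fixed fine partition. The deformation has to be cut off at $\partial U$, and this makes the walls more complicated. For generic $U$, an orbit meets $\partial U$ at most $d$ times. So the total cost is bounded independently of $n$, and $n$ steps of expansion pay for it.

The main new ingredient is a deformation whose cost does not depend on how unevenly $f^n$ stretches different directions, nor on how fine the fixed partition is. It is constructed in Section 5.

We leave the following open.

\medskip\noindent
{\bfseries Unsolved Problem}
\begin{itemize}
\item Can the iterate also be removed from the theorem of \cite{FJ93} on hyperbolic sets?
\item Can the cell structure in Theorem \ref{th:main} be taken to be a triangulation?
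\end{itemize}

\section{Preliminary}
We first reduce to affine maps, and then collect what we need from PL topology.

\begin{lemma}\label{lem:affine}
The map $f$ is topologically conjugate to an expanding map of a closed affine manifold which is affine in affine charts.
\end{lemma}

\begin{proof}
The argument is known (cf.\ \cite{DL}), and we include it for convenience. By the theorem of Shub and Gromov (\cite{Shub}, \cite{Gromov}; see \cite{Dek} for the formulation), we may assume the following. We have $M=\Gamma\backslash\mathcal G$, where $\mathcal G$ is a simply connected nilpotent Lie group and $\Gamma\subset\mathcal G\rtimes\mathrm{Aut}\,\mathcal G$ has finite image $\Gamma_0$ in $\mathrm{Aut}\,\mathcal G$. The map $f$ is an expanding map induced by some $\alpha\in\mathcal G\rtimes\mathrm{Aut}\,\mathcal G$ with $\alpha\Gamma\alpha^{-1}\subset\Gamma$. The eigenvalues of the linear part $A$ of $\alpha$ on the Lie algebra $\mathfrak g$ have modulus greater than one.

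Let $D$ act as $\log|\mu|$ on the generalized eigenspace of $A$ for $\mu$. It is a derivation of $\mathfrak g$ with positive eigenvalues. It commutes with $A$, and also with $\Gamma_0$, since a power of $A$ centralizes $\Gamma_0$.

The adjoint action of $\mathcal G$ on the hyperplane $D+\mathfrak g$ of $\mathfrak g\rtimes\mathbb RD$ is affine. The orbit map $\exp X\mapsto D-DX+\cdots$ is triangular with respect to the eigenspaces of $D$, so it is a diffeomorphism. It turns automorphisms commuting with $D$ into linear maps. Thus $\Gamma$ and $\alpha$ act affinely.
\end{proof}

Theorem \ref{th:main} is invariant under topological conjugacy, so from now on $M$ and $f$ are affine.

In the rest of this section and in Section 5, all spaces are polyhedra and all homeomorphisms are PL. A homeomorphism \emph{preserves} a family of sets if it maps each of them onto itself. We write $\sd$ for barycentric subdivision. We use four standard facts. The first two are \cite[2.25 and 3.8]{RS}, whose proofs respect a given finite family of subpolyhedra (see also \cite{Stone}). The last is from \cite{Zeeman}.
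\begin{description}
\item[(P1)] If a compact subpolyhedron has local collars in which given subpolyhedra are products, then it has a collar in which they are products.
\item[(P2)] Consider two derived neighborhoods of a subpolyhedron $F$, taken in triangulations in which $F$ is full and given subpolyhedra are subcomplexes. They correspond under a homeomorphism preserving $F$ and these subpolyhedra.
\item[(P3)] By coning, an isomorphism between the face posets of two complexes of PL balls is induced by a homeomorphism. Likewise, a cell-preserving homeomorphism of a subcomplex extends to a cell-preserving homeomorphism which is the identity on the cells disjoint from the subcomplex.
\item[(P4)] Let a hyperplane be given in an affine chart containing a subcomplex $T_0$ of a linear triangulation $T$. Derive $T$, placing the center of a simplex of $T_0$ on the hyperplane whenever the hyperplane meets its interior, and using barycenters otherwise. Then each new simplex in $T_0$ lies on one side of the hyperplane. After $k$ such steps, the subdivision is carried simplicially onto $\sd^kT$ by a homeomorphism preserving the simplices of $T$.
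\end{description}

\begin{defi}
A \emph{partition} of a compact polyhedron $X$ is an ordered cover $Y=(Y_1,\dots,Y_m)$ by closed subpolyhedra, called \emph{regions}. Its \emph{wall set} $W(Y)$ consists of the points in at least two regions. A \emph{stratum} is a maximal set of points which belong to exactly the same regions.

Divide $\mathbb R^k$ into the sectors
$$S_i=\{x_1,\dots,x_{i-1}\ge0,\ x_i\le0\}\ \ (1\le i\le k),\qquad S_{k+1}=\{x_1,\dots,x_k\ge0\}.$$
We say that $Y$ is \emph{transverse} to a finite family $\mathcal Z$ of subpolyhedra if each point has a neighborhood of the form $\mathbb R^k\times Z$ in which the nonempty regions are the sets $S_i\times Z$ and each member of $\mathcal Z$ has the form $\mathbb R^k\times Z'$. We say that $Y$ is \emph{simple} if this holds for $\mathcal Z=\emptyset$ with $Z$ a Euclidean space.

Let $T$ be a triangulation with barycentric coordinates $x_v$, and let $w_v>0$ be weights. The \emph{dual partition} has the regions $\{w_vx_v=\max_uw_ux_u\}$. Its regions and their intersections are the dual cells of $T$ for a suitable derived subdivision. So changing the weights changes it only by a simplex-preserving homeomorphism.
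\end{defi}

\begin{lemma}\label{lem:simple}
\begin{enumerate}
\item The sectors $S_i$ can be permuted arbitrarily by homeomorphisms of $\mathbb R^k$. Uniting regions of a simple (or transverse) partition gives a simple (or transverse) partition.
\item The dual partition of a triangulated PL manifold is simple.
\item If $Y\times\mathbb R$ is simple, then so is $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The formula $x_i=\max_{j>i}y_j-y_i$ defines a homeomorphism from $\mathbb R^{k+1}/\mathbb R(1,\dots,1)$ to $\mathbb R^k$ which takes $\{y_i=\max_jy_j\}$ to $S_i$. This gives the symmetry. Uniting $S_k$ and $S_{k+1}$ gives the model for $k-1$, multiplied by $\mathbb R$.

2. Let $\tau$ be a simplex with a vertex $v_0$. Near an interior point of $\tau$, the functions $w_vx_v-w_{v_0}x_{v_0}$ ($v\in\tau$) and $x_u$ ($u\notin\tau$) give a chart with values in the product of $\mathbb R^{\dim\tau}$ and the cone on the link of $\tau$. In this chart we see the symmetric model of 1.

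3. The link of the origin in the symmetric model is the dual partition of the boundary of a simplex, and so it is simple. By 1 and the PL invariance of links, all links in a simple partition are simple. The germ of $Y$ at $x$ is the germ, at a suspension point, of the link of $(x,0)$ in $Y\times\mathbb R$.
\end{proof}

\begin{defi}
Let $F_1\subset\dots\subset F_m=X$ be closed subpolyhedra, and $\mathcal Z$ a finite family of subpolyhedra. Choose successively a derived neighborhood $N_a$ of $F_a$, in a triangulation in which $F_a$ is full and in which $F_1,\dots,F_m$, $N_1,\dots,N_{a-1}$ and the members of $\mathcal Z$ are subcomplexes. The partition with regions $\overline{N_a-(N_1\cup\dots\cup N_{a-1})}$ is a \emph{thickening} of $(F_a)$ relative to $\mathcal Z$.

By (P2), it is unique up to a homeomorphism preserving $\mathcal Z$. We may take $N_a=\{\psi_a\le\varepsilon_a\}$, where $\psi_a\ge0$ is any PL function with zero set $F_a$ and $\varepsilon_1>\varepsilon_2>\cdots>0$ are successively small enough.

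A thickening of a partition $Y$ means a thickening of the sets $F_a=Y_1\cup\dots\cup Y_a$, with the regions of $Y$ added to $\mathcal Z$.
\end{defi}

\begin{lemma}\label{lem:dual}
Color the vertices of a triangulation $T$ by $1,\dots,m$, and let $F_a$ be the full subcomplex on the vertices of color at most $a$. Then a simplex-preserving homeomorphism carries a thickening of $(F_a)$ relative to the simplices to the partition whose $a$th region is the union of the dual regions of color $a$.
\end{lemma}

\begin{proof}
Let $\varphi_a$ be the sum of the barycentric coordinates of color $a$, and use $\psi_a=\varphi_{a+1}+\dots+\varphi_m$. The $a$th region of the thickening is
$$\{\psi_1\ge\varepsilon_1,\ \dots,\ \psi_{a-1}\ge\varepsilon_{a-1},\ \psi_a\le\varepsilon_a\}.$$
Let $\tau$ be a simplex and $I$ a nonempty set of colors. Since the $\varepsilon_a$ decrease, the intersection of $\tau$ with the regions indexed by $I$ is nonempty if and only if all colors of $I$ occur in $\tau$. It is then a convex polytope, whose boundary is the union of the other such polytopes with $\tau'\subset\tau$ and $I'\supset I$.

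The same description holds for the regions $\{\varphi_a=\max_b\varphi_b\}$. By (P3) the two partitions correspond under a simplex-preserving homeomorphism. Finally, $\{\varphi_a=\max_b\varphi_b\}$ is the union of the dual regions of color $a$ for a derived subdivision in which the center of each simplex gives equal values to its nonzero $\varphi_b$.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $Y$ be a partition of $X$, and $F_a=Y_1\cup\dots\cup Y_a$.
\begin{enumerate}
\item If $Y$ is transverse to $\mathcal Z$, then a homeomorphism preserving $\mathcal Z$ carries $Y$ to its thickening relative to $\mathcal Z$.
\item Suppose that $Y$ is simple. Let $\psi$ be linear on a triangulation in which the regions are subcomplexes, let $t_1>\dots>t_m$ differ from its values at the vertices, and put $P_a=\{\psi\le t_a\}$. Let $(N_a)$ define a thickening of $Y$ relative to the $P_a$. Then a homeomorphism supported arbitrarily near $P_1$ carries each $F_a$ to
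$$F_a'=F_a\cup\bigcup_{b\le a}(N_b\cap P_b).$$
\end{enumerate}
\end{lemma}

\begin{proof}
In case 1 put $P_a=X$. In case 2, the partition is a product with an interval near each level $\{\psi=t_a\}$. By Lemma \ref{lem:simple} it is therefore transverse to $\mathcal Z=\{P_1,\dots,P_m\}$. In this case we discard $P_a$ from $\mathcal Z$ after the $a$th step below.

We enlarge the regions one at a time. Suppose that the first $a-1$ have been enlarged and that the current partition is transverse to $\mathcal Z$. Let $X'$ be the union of its regions of index at least $a$. Let $\Sigma$ be the intersection of the $a$th region with the union of the later ones.

In a model chart meeting $j$ earlier regions, with the sectors in the given order, we have $X'=\{x_1,\dots,x_j\ge0\}$ and $\Sigma=X'\cap\{x_{j+1}=0\}$. By (P1), $\Sigma$ has a bicollar $\Sigma\times[-1,2]$ in $X'$, with the $a$th region on the negative side. In it the members of $\mathcal Z$ and the traces of the earlier regions are products, and so are the later regions on the positive side. Near $P_a$ the $a$th region is $F_a\cap X'$. By (P2) we can therefore choose the bicollar so that, near $P_a$, the set $N_a$ meets the later regions in $\Sigma\times[0,1]$.

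An isotopy of the bicollar now adds $(\Sigma\cap P_a)\times[0,1]$ to the $a$th region. In case 1 it is a push along the intervals. In case 2 the frontier $\Sigma_0$ of $\Sigma\cap P_a$ has a bicollar in $\Sigma$ compatible with the regions. Near $\Sigma_0$ we end the push by the product of the identity of $\Sigma_0$ and a planar isotopy which bends a line into a step.

This isotopy of $X'$ preserves the traces of the earlier regions and the remaining members of $\mathcal Z$. By Lemma \ref{lem:simple} and (P1), the frontier of $X'$ has a compatible collar in the union of the earlier regions. Using this collar, we extend the isotopy to $X$ so that it preserves those regions. The new partition is transverse to $\mathcal Z$, and the induction continues.
\end{proof}

\section{Fundamental regions}
In this section we construct the region in which the deformations take place. It is a marker set in the sense of Krieger \cite{Krieger}. For the use of general position in such constructions, compare \cite{Lind} and \cite{BC}.

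Fix $n\ge1$. Let $\Per$ be the finite set of periodic points of period at most $n$, and put
$$E=f^{-n}(\Per),\qquad \Pi=f^{-1}(E)-E.$$

\begin{prop}\label{prop:marker}
There exist a continuous function $u:M\to\mathbb R$ and $\delta>0$ satisfying the following.
\begin{enumerate}
\item If $u(x)>0$, then $u(f^jx)\le0$ for $1\le j\le n$.
\item We have $u\le0$ on $E$ and $u>2\delta$ on $\Pi$.
\item The orbit of every point outside $E$ meets $\{u>2\delta\}$.
\item No orbit meets $\{u=\delta\}$ at more than $d$ times.
\end{enumerate}
\end{prop}

\begin{proof}
A generic $g\in C^\infty(M)$ has the following properties for every rational $\theta$.
\begin{itemize}
\item[(a)] We have $g(y)-g(z)\ne\theta$ for distinct preperiodic points $y,z$.
\item[(b)] Let $i_0,\dots,i_d$ be distinct, and different from all of $j_0,\dots,j_d$. Then no point $x$ with infinite orbit satisfies $g(f^{i_k}x)-g(f^{j_k}x)=\theta$ for all $k$.
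\end{itemize}
Indeed, (a) is a countable family of open dense conditions. For (b), bump functions at the points $f^{i_k}x$ add independent constants to these $d+1$ functions on a compact neighborhood of $x$. The image of this neighborhood in $\mathbb R^{d+1}$ has measure zero, so the condition is open and dense there. Countably many neighborhoods suffice.

Choose such a $g$ which is close to $1$ on $f^{-1}(\Per)-\Per$ and close to $0$ on the rest of the finite set $f^{-1}(E)$. Put
$$u(x)=g(f^nx)-\max\{g(f^jx):0\le j\le2n,\ j\ne n\}.$$
Then 1 holds, $u\le0$ on $E$, and $u>0$ on $\Pi$. By 1, (a) and (b), statement 4 holds for every rational $\delta>0$.

\medskip
Claim. Every minimal set $X_0$ disjoint from $\Per$ meets $\{u>0\}$.

\emph{Proof of Claim.} If $X_0$ is a cycle, its period exceeds $n$, and $g$ has a unique maximum on it by (a). This gives the claim.

Otherwise take $x\in X_0$, which has infinite orbit. Put $\mu=\max_{0\le j\le n}g\circ f^j$. We show that $u(f^tx)\ge0$ for infinitely many $t$. If $\mu$ is constant on $X_0$, then $g(f^jx)=\max_{X_0}g$ for infinitely many $j$, which suffices. If not, there are arbitrarily large $k<k'<k''$ such that $\mu(f^{k'}x)$ exceeds both $\mu(f^kx)$ and $\mu(f^{k''}x)$. The maximum of $g(f^jx)$ over $k\le j\le k''+n$ is then attained at some $j$ with $k+n<j<k''$, and $u(f^{j-n}x)\ge0$.

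By (b) with $\theta=0$, we have $u(f^tx)=0$ for only finitely many $t$. This proves the Claim.

\medskip
Let $V$ be an open neighborhood of $\Pi$ on which $\inf u>0$. Let $O$ be the preimage under $f^n$ of a small metric neighborhood of $\Per$. Since $f$ is expanding, $f^{-1}(O)\subset O\cup V$, and only the points of $E$ stay in $O$ forever. So an orbit which starts outside $E$ and avoids $V$ eventually lies in the compact invariant set $X$ of points whose orbits avoid $O\cup V$.

Every orbit in $X$ accumulates on a minimal set, and so meets $\{u>0\}$ by the Claim. By compactness, 2 and 3 hold for a small rational $\delta>0$.
\end{proof}

\section{Markov cell structures}
In this section we prove the main theorems.

\begin{theorem}\label{th:main}
Every expanding map of a closed manifold has a Markov cell structure. The cells can be taken arbitrarily small.
\end{theorem}

We first fix the grids. Take a triangulation of $M$ by affine simplices, and divide each $k$-simplex into $k+1$ convex combinatorial cubes in the standard way. Identify each cube with a unit cube by a map which is affine on the simplices of a derived subdivision, compatibly on faces.

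For a large integer $\nu$, let $Q$ be the cubulation obtained by dividing all edges into $\nu$ equal parts. Let $Q_j$ be obtained from $Q$ by dividing all edges into $2^j$ equal parts. The triangulation $\sd Q_j$ refines the derived subdivision above, so its simplices are affine.

\emph{We multiply all distances by $\nu$.} The cubes of $Q$ are then uniformly bi-Lipschitz to unit cubes. Combinatorial balls of a given radius in $Q_j$ have finitely many types, independently of $\nu$ and $j$. The metric and the grids are lifted to finite covers of $M$. All balls are closed, and $\nu$ is so large that the balls we use lie in affine charts.

\begin{defi}
A partition $Y$ has \emph{complexity at most $c$} on a subset $X$ of an affine chart if $W(Y)\cap X$ lies in a union of $c$ affine hyperplanes.
\end{defi}

This notion is unchanged by affine maps, however much they distort angles.

Given $r$, let $K$ be the dual partition of $\sd Q_r$ for some weights $w_v\in\{1,2\}$, with its regions in a fixed order. Its strata are the open cells of a regular CW decomposition of $M$. The following proposition will be proved in Section 5.

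\begin{prop}\label{prop:deform}
There are constants $R\ge1$, $c_0$ and a nondecreasing function $\Phi$ with $\Phi(c)\ge c$, such that for every $c$ there are $r$, $\rho\in(0,1)$ and $\Lambda\ge1$ for which the following holds, for all large $\nu$, all weights and all closed sets $U\subset M$.

The partition $K$ has complexity at most $c_0$ on every $\rho$-ball. Let $\pi:M'\to M$ be a finite covering. Let $Y$ be a simple partition of $M'$ of complexity at most $c$ on every $R$-ball meeting $\pi^{-1}(U)$. One can assign to $Y$ a PL homeomorphism $s$ of $M'$ and a simple partition $\hat Y$ with $W(\hat Y)\supset s(W(Y))$, so that:
\begin{enumerate}
\item The map $s$ moves points by at most $R$, and $s^{-1}$ is $\Lambda$-Lipschitz. Outside the $R$-neighborhood of $\pi^{-1}(U)$ we have $s=\mathrm{id}$ and $\hat Y=Y$.
\item On $\pi^{-1}(U)$ we have $\hat Y=\pi^{-1}(K)$.
\item If $Y$ has complexity at most $c'$ on the $R$-ball at $x$, then $\hat Y$ has complexity at most $\Phi(c')$ on the $\rho$-ball at $x$.
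\item Identify the $R$-ball at $x$ with its image under $\pi$. Then $s(x)$ and the germ of $\hat Y$ at $x$ depend only on the restriction of $Y$ to this ball, and not on the covering.
\end{enumerate}
Here restrictions of partitions are compared as ordered families, with empty regions omitted.
\end{prop}

It is essential that $c_0$ and $\Phi$ do not depend on $c$ or $r$.

\begin{proof}[Proof of Theorem \ref{th:main}]
We choose the constants in the following order.

Enlarge $c_0$, depending only on $d$ and $\lambda$, so that for large $\nu$ there is a convex polytope with at most $c_0$ facets between any two concentric balls of radii $1$ and $\lambda^{1/2}$. Put $c_{i+1}=\Phi(c_i)$, and take $r,\rho,\Lambda$ for $c=c_d$.

Suppose that $x_v$ is a largest barycentric coordinate of a point $q$ in $\sd Q_r$, that $w_v=2$, and that the neighbors of $v$ have weight $1$. Then $w_vx_v$ exceeds all its competitors at $q$ by at least $1/(d+1)$. We decrease $\rho$ so that in this situation the $\rho$-ball at $q$ misses $W(K)$.

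Put $R'=R/(\lambda-1)$, and choose $n$ with
\begin{equation}\label{eq:n}
\lambda^n>\Lambda,\qquad \lambda^n\rho>R+R'+1.
\end{equation}
Take $u$ and $\delta$ from Proposition \ref{prop:marker}, and put $U=\{u\ge\delta\}$. By compactness there is $L$ such that every point of $\{u\ge\delta/2\}$ reaches $\{u>2\delta\}$ within $L$ steps.

The integer $\nu$ is chosen last, as large as needed below. Note that disjoint compact sets which do not depend on $\nu$ become arbitrarily far apart. For each $q\in\Pi$ we give weight $2$ to one vertex with largest barycentric coordinate at $q$. All other weights are $1$. For each $p\in\Per$ we take a polytope $B_p$ as above, centered at $p$.

Let $Y^0$ be the partition whose regions are the $B_p$, the regions of $K$ meeting $U$ in their given order, and the closure of the rest. It is simple by Lemma \ref{lem:simple}. For $t\ge1$, apply Proposition \ref{prop:deform} to the covering $\pi=f^t:M\to M$ and the partition $Y^{t-1}$. Call the results $s_t$ and $Y^t$.

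Let $d_t$ be the distance of the Riemannian metric pulled back by $f^t$. Then $d_t\ge\lambda d_{t-1}$. The pulled-back affine structure does not depend on $t$.

\medskip
Claim 1. The hypothesis of Proposition \ref{prop:deform} holds at every step.

\emph{Proof of Claim 1.} Call $t\ge0$ a \emph{visit} of $x$ if $f^tx$ is within $2R$ of $U$. The visit is \emph{deep} if the unit ball at $f^tx$ lies in $U$, and \emph{marginal} otherwise. For large $\nu$ we have $u(f^tx)>\delta/2$ at every visit. So two visits differ by more than $n$.

For large $\nu$, no point has $d+1$ consecutive marginal visits. Indeed, the first would be followed by a deep visit within $L$ steps, so all of them would occur within $L$ steps. Letting $\nu\to\infty$ and taking a limit, we would get an orbit meeting $\{u=\delta\}$ at $d+1$ times.

For a visit $t$ of $x$, let $i(t)\le d$ be the number of marginal visits up to time $t$ since the last deep one, counting from time $0$ if there is none. We show by induction on $t$, for all $x$ at once, that $Y^t$ is defined and that at a visit $t$ it has complexity at most $c_{i(t)}$ on the $d_t$-ball of radius $\rho$ at $x$. This is clear for $t=0$.

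Let $t\ge1$ be a visit, and let $B$ be the $d_t$-ball of radius $R$ at $x$. At earlier times which are not visits, the partition does not change on $B$. If there is no earlier visit, then $Y^{t-1}=Y^0$ on $B$. The only walls there belong to one $B_p$, so the complexity is at most $c_0$. If $t'$ is the previous visit, then $Y^{t-1}=Y^{t'}$ on $B$. By \eqref{eq:n}, $B$ lies in the $d_{t'}$-ball of radius $\rho$ at $x$, so the complexity is at most $c_{i(t')}\le c_d$.

Thus $Y^t$ is defined. The bound at time $t$ follows from Proposition \ref{prop:deform}(2) if the visit is deep, and from (3) if it is marginal. This completes the proof of Claim 1.

\medskip
The limits
$$H_t=\lim_{j\to\infty}s_{t+j}\circ\dots\circ s_{t+1}$$
exist uniformly, and $H_t$ moves points by at most $R'$ in $d_t$. Write $H=H_0$.

\medskip
Claim 2. The map $H$ is a homeomorphism, and hence so is every $H_t$.

\emph{Proof of Claim 2.} As a uniform limit of homeomorphisms, $H$ is onto. Suppose that $H(x)=H(y)=z$, and let $x_t,y_t$ be the images of $x,y$ under $s_t\circ\dots\circ s_1$. They are within $R'$ of $z$ in $d_t$. If $s_t^{-1}$ moves either of them, then $f^tz$ is within $R+R'$ of $U$, and so $u(f^tz)>0$. Such times differ by more than $n$. Therefore
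$$d_0(x,y)\le 2R'\,\Lambda^{1+t/n}\lambda^{-t},$$
which tends to zero by \eqref{eq:n}. This proves Claim 2.

\medskip
Claim 3. If $u(f^tx)>3\delta/2$, then $f^t(H_t(x))=H(f^t(x))$.

\emph{Proof of Claim 3.} On $f^{-t}(U)$, both $Y^t$ and $f^{-t}(Y^0)$ equal $f^{-t}(K)$. Apply Proposition \ref{prop:deform}(4) and induction on $j$. We obtain
$$Y^{t+j}=f^{-t}(Y^j),\qquad f^t\circ s_{t+j}=s_j\circ f^t$$
at all points whose image under $f^t$ is farther than $R(\lambda^{-1}+\dots+\lambda^{-j})$ from $M-U$. For large $\nu$, the set $\{u>3\delta/2\}$ is farther than $2R'$ from $M-U$. Claim 3 follows.

\medskip
Let $O$ be the interior of the union of the regions of $K$ contained in $\{u>3\delta/2\}$. The \emph{cells of level $0$} are of two kinds:
\begin{itemize}
\item the sets $H(e)$, where $e\subset O$ is an open cell of $K$;
\item the sets $H(\operatorname{int}B_p)$, where $p\in\Per$.
\end{itemize}
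Each is a stratum of $H(Y^0)$. Its closure is a closed ball and a union of strata. The diameters of these balls in the original metric tend to zero as $\nu\to\infty$.

The \emph{cells of level $t$} are the components of the preimages of the cells of level $0$ under $f^t$. The map $f^t$ sends the closure of each homeomorphically onto the closure of a cell of level $0$.

\medskip
Claim 4. Every cell $e'$ of level $t\ge1$ lies in a single stratum of $H(Y^0)$.

\emph{Proof of Claim 4.} Suppose that $e'$ lies over a cell $H(e)$ of the first kind. By Claims 2 and 3, $e'=H_t(\tilde e)$ for a component $\tilde e$ of $f^{-t}(e)$. The walls of $Y'=s_t\circ\dots\circ s_1(Y^0)$ are contained in $W(Y^t)$. Hence every $d$-cell of $f^{-t}(K)$ adjacent to $\tilde e$ lies in one region of $Y'$, and $\tilde e$ lies in one stratum of $Y'$. Since $H_t(Y')=H(Y^0)$, we are done in this case.

Now suppose that $e'$ lies over $H(\operatorname{int}B_p)$. For any fixed $j$, the maps $s_1,\dots,s_j$ are the identity near $\Per$ when $\nu$ is large. So $H$ and $H^{-1}$ move the points near $\Per$ arbitrarily little. We may thus assume that every $H(\operatorname{int}B_p)$ lies between the balls of radii $\lambda^{-1/6}$ and $\lambda^{2/3}$ at $p$. Then $e'$ is within $\lambda^{2/3-t}$ of a point $x\in e'$ with $f^tx=p$.

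Case 1. If $x\in\Per$, then $e'\subset H(\operatorname{int}B_x)$.

Case 2. If $x\in E-\Per$, then the connected set $e'$ is far from $U\cup\Per$, and so it misses the walls of $H(Y^0)$.

Case 3. Otherwise $q=f^{t'}x\in\Pi$ for some $0\le t'<t-n$, and $f^{t'}(e')$ is within $\lambda^{-n}$ of $q$. The maps $s_1,\dots,s_n$ are the identity on the $(R'+1)$-ball at $q$, since $u(f^jq)\le0$ for $1\le j\le n$. Hence $H^{-1}(f^{t'}(e'))$ is within $(R'+1)\lambda^{-n}<\rho$ of $q$. By the choice of weights it lies in an open $d$-cell of $K$, and this cell is contained in $O$. So $e'$ lies in a cell of level $t'$ of the first kind, for which the assertion is known.

This completes the proof of Claim 4.

\medskip
Let $\Omega$ be the union of the cells of level $0$. It is open, and for large $\nu$ it contains $\Per\cup\{u\ge2\delta\}$. By Proposition \ref{prop:marker}(3), every orbit meets $\Omega$. By compactness, the entrance time
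$$\tau(x)=\min\{t\ge0:f^tx\in\Omega\}$$
is bounded.

Let $e(x)$ be the cell of level $\tau(x)$ containing $x$. For $t<\tau(x)$, the cell $f^t(e(x))$ lies in one stratum by Claim 4, and so it misses $\Omega$. Hence $\tau$ is constant on $e(x)$. The sets $e(x)$ therefore form a finite decomposition $\mathcal C$ of $M$ into disjoint open cells whose closures are closed balls.

Let $y$ be a point of the boundary sphere of $e(x)$, and put $t=\tau(x)$. Since $\{\tau<t\}$ is open, $\tau(y)\ge t$. So $f^t(e(y))$ is a cell of some level and lies in one stratum. This stratum meets the boundary sphere of $f^t(e(x))$, and is therefore contained in it. By connectedness, $e(y)$ is contained in the boundary sphere of $e(x)$. In particular it has smaller dimension than $e(x)$. Thus $\mathcal C$ is a regular CW decomposition. Its cells are as small as we like, so $f$ is injective on their closures.

If $\tau(x)\ge1$, then $f(e(x))=e(f(x))$. If $\tau(x)=0$, the component of $f^{-1}(e(f(x)))$ through $x$ is a cell of positive level. By Claim 4 it lies in the stratum $e(x)$. In both cases $e(f(x))\subset f(e(x))$. Since $x$ is arbitrary, the image of every cell is a union of cells.
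\end{proof}

\begin{theorem}\label{th:tile}
Let $A$ be an integer $d\times d$ matrix whose eigenvalues all have modulus greater than one. Then $\mathbb R^d$ has a locally finite, $\mathbb Z^d$-invariant regular CW decomposition such that $A$ maps each closed cell onto a union of cells.
\end{theorem}

\begin{proof}
The matrix induces a map of $\mathbb R^d/\mathbb Z^d$ which is expanding for a suitable flat metric. Lift a Markov cell structure for this map to $\mathbb R^d$.
\end{proof}

\section{Deformation of partitions}
In this section we prove Proposition \ref{prop:deform}. We first move the walls into a cubical grid whose fineness at each place depends only on the complexity there. We then move them into the walls of $K$ by a much smaller deformation, taken from a fixed finite list.

All partitions are on a finite cover $M'$ of $M$. For a set $X$, let $\St(X)$ be the union of the closed $d$-cubes of $Q$ meeting $X$, and let $\St^k$ be the $k$th iterate of $\St$.

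\subsection{Rectilinear partitions}

\begin{defi}
A set is \emph{rectilinear} if it is a subcomplex of some $Q_j$. A simple partition is \emph{$j$-rectilinear} in a $d$-cube $\sigma$ of $Q$ if each $d$-cube of $Q_j$ in $\sigma$ is contained in a region. It is \emph{rectilinear} in $\sigma$ if this holds for some $j$.
\end{defi}

Let $F$ be a subcomplex of $Q_j$. On each cube of $Q_j$, regarded as a unit cube, let $\psi_F$ be the $\ell^\infty$-distance to the part of $F$ in that cube, or $1$ if this part is empty. These definitions agree on common faces. So $\psi_F$ is a PL function with zero set $F$, and its dyadic sublevel sets are rectilinear. It follows that every increasing sequence of rectilinear sets ending with $M'$ has a rectilinear thickening.

\begin{lemma}\label{lem:rect0}
Let $G=Q_j$ and $k\ge1$. A homeomorphism preserving the cubes of $G$ carries all closed dual cells of $\sd^kG$ to rectilinear sets.
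\end{lemma}

\begin{proof}
Suppose that $Z$ is a decomposition of $M'$ as a complex of rectilinear PL balls. Suppose also that it has a derived subdivision $Z'$ which is the image of $\sd^kG$ under a cube-preserving homeomorphism. For $k=1$ we can take $Z=G$.

Color the vertices of $Z'$ by the dimensions of the corresponding cells of $Z$. The full subcomplexes in Lemma \ref{lem:dual} are then the skeleta of $Z$, which have a rectilinear thickening. By that lemma and the uniqueness of thickenings, a homeomorphism preserving the simplices of $Z'$ makes the union of the dual regions of each color rectilinear. Dual regions of the same color are disjoint. So each of them becomes rectilinear, and so do their intersections. This proves the assertion for $k$.

The resulting complex of dual cells has a derived subdivision which is the image of $\sd^{k+1}G$. It serves as $Z$ for $k+1$.
\end{proof}

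\begin{lemma}\label{lem:rect1}
Let $Y$ be simple, and let $\sigma$ be a $d$-cube of $Q$. There is a homeomorphism supported in $\St(\sigma)$ such that the image of $Y$ is rectilinear in $\sigma$, and also in every $d$-cube of $Q$ in which $Y$ is rectilinear.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:thick}(2) with $\psi=\psi_\sigma$ and suitable dyadic values $t_a\in(0,1)$. Before choosing the $N_a$, fix $G=Q_j$ so fine that:
\begin{itemize}
\item the $P_a$ are subcomplexes of $G$;
\item the cubes of $G$ meeting $P_1$ lie in $\St(\sigma)$;
\item $Y$ is $j$-rectilinear in every cube in which it is rectilinear.
\end{itemize}
Take the thickening $Y^+$, defined by $(N_a)$, relative to the cubes of $G$. The lemma moves $Y$, within $\St(\sigma)$, to a simple partition $Y'$. Since the $P_b$ decrease, the unions of its first $a$ regions can be written as
\begin{equation}\label{eq:partial}
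F_a'=F_a\cup\bigcup_{b\le a}\bigl((N_1\cup\dots\cup N_b)\cap P_b\bigr).
\end{equation}

By (P4), a homeomorphism preserving the cubes of $G$ makes all $F_a$ full subcomplexes of some $\sd^kG$. Color each vertex by the least $a$ for which it lies in the image of $F_a$. By Lemma \ref{lem:dual} and uniqueness, a cube-preserving homeomorphism takes the regions of $Y^+$ to unions of dual cells of $\sd^kG$. By Lemma \ref{lem:rect0}, there is then a cube-preserving homeomorphism $h$ such that all the sets $h(N_1\cup\dots\cup N_b)$ are rectilinear.

By (P3), choose a cube-preserving $h'$ which equals $h$ on $P_1$ and is supported in $\St(\sigma)$. The images under $h'$ of all the terms in \eqref{eq:partial} other than $F_a$ are rectilinear. In $\sigma\subset P_m$ the term $F_a$ is redundant. In a cube of $Q$ in which $Y$ is rectilinear, each $d$-cube of $G$ is contained in $F_a$ or has its interior disjoint from $F_a$, and $h'$ preserves this. Thus $h'(Y')$ is as required.
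\end{proof}

\begin{lemma}\label{lem:rect2}
There is a nondecreasing function $\Psi$, independent of $\nu$, with the following property. Let $Y$ be simple and of complexity at most $c$ on $\St^3(\sigma)$. Then there is a homeomorphism $s$ supported in $\St^3(\sigma)$ such that:
\begin{enumerate}
\item $s^{-1}$ is $\Psi(c)$-Lipschitz, and $s(Y)$ has complexity at most $\Psi(c)$ on $\St^3(\sigma)$;
\item $s(Y)$ is $\Psi(c)$-rectilinear in $\sigma$ and in every cube in which $Y$ is $c$-rectilinear.
\end{enumerate}
It can be chosen to depend only on $c$, on the image of $\sigma$ in $M$, and on the restriction of $Y$ to $\St^3(\sigma)$.
\end{lemma}

\begin{proof}
Apply (P4) to $T=\sd Q_c$, $T_0=\St^2(\sigma)$ and $c$ hyperplanes containing the walls. We obtain a homeomorphism $z$ which preserves the cubes of $Q_c$ and is supported in $\St^3(\sigma)$. Its inverse is affine on each simplex of $\sd^{c+1}Q_c$. The shapes and sizes of these simplices are controlled by $c$, and their images have bounded diameter. So the Lipschitz constant of $z^{-1}$ and the complexity of $z(Y)$ on $\St^3(\sigma)$ are bounded in terms of $c$. This is true however close together the hyperplanes are.

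Every $d$-simplex of $\sd^{c+1}Q_c$ in $\St^2(\sigma)$ lies in a region of $z(Y)$. Hence, up to cubical isomorphism, the ordered partition $z(Y)$ in the interior of $\St^2(\sigma)$ belongs to a finite list depending only on $c$. For each member of the list which occurs, fix one homeomorphism given by Lemma \ref{lem:rect1}. Let $s$ be $z$ followed by this homeomorphism. The bounds follow from the finiteness of the list.

For the last statement, fix one choice of hyperplanes and of cubical isomorphism for each set of local data.
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Proposition \ref{prop:deform}]
Step 1. Divide the $d$-cubes of $Q$ in $M$ into $\chi$ classes, so that distinct cubes of one class have disjoint sets $\St^3(\sigma)$. The number $\chi$ can be taken independent of $\nu$. Lift the classes to $M'$, and put $U'=\pi^{-1}(U)$.

In $\chi$ rounds, one for each class, apply Lemma \ref{lem:rect2} to all cubes $\sigma\subset\St^4(U')$ of that class. As the parameter for $\sigma$, use the least integer $j$ such that the current partition has complexity at most $j$ on $\St^3(\sigma)$ and is $j$-rectilinear in all previously treated cubes there.

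Let $s'$ be the composite homeomorphism, and put $Y'=s'(Y)$. The number of rounds is bounded, and each round acts and depends on the data within a bounded distance. So the displacement of $s'$ and its range of dependence are bounded independently of $c$, and we take $R$ much larger than these bounds.

The complexity of $Y'$ on the unit ball at $x$ is then bounded in terms of the complexity of $Y$ on the $R$-ball at $x$ alone. The Lipschitz constant of $s'^{-1}$ is bounded in terms of $c$. There is also $r\ge3$, depending only on $c$, such that $Y'$ is $r$-rectilinear in all cubes of $\St^4(U')$. This defines $r$.

\medskip
Step 2. For a cube $e$ of $Q_r$, let $D(e)\subset\sd Q_r$ be its dual cell. It is a cone whose apex is the center of $e$. Let $\mathcal D$ be the complex formed by the dual cells meeting $\St^2(U')$ and their faces.

Color each vertex of $\sd Q_r$ by the first region of $Y'$ containing it. Let $Y''$ be obtained from $K$ by uniting the regions of equal color. We construct a cell-preserving homeomorphism of $\mathcal D$ which carries $Y'$ to $Y''$.

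First fix $D(e)\in\mathcal D$. Near a point of $D(e)$ in an open cube $e'$, the manifold is the product of $e'$ and a normal cone. The regions of $Y'$ depend only on the normal coordinates, and the dual cells depend only on the coordinates in $e'$. By Lemma \ref{lem:simple}(3), the restriction of $Y'$ to $D(e)$ is therefore transverse to the faces of $D(e)$. The unions $Y_1'\cup\dots\cup Y_a'$ meet $D(e)$ in the full subcomplexes on the colors at most $a$. Lemmas \ref{lem:thick}(1) and \ref{lem:dual} now give a face-preserving homeomorphism $g_e$ of $D(e)$ carrying $Y'$ to $Y''$.

We make these compatible by induction on $\dim D(e)$. Suppose that the required homeomorphism $s''$ is defined on the boundary of $D(e)$. Then $g_e^{-1}\circ s''$ preserves $Y'$ on the boundary. Since the nonempty regions of $Y'$ in $D(e)$ are subcones, the conical extension of this map preserves them. We define $s''$ on $D(e)$ as this extension followed by $g_e$. Finally, we extend $s''$ from $\mathcal D$ to $M'$ by (P3).

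We fix the choice of $g_e$ once for each combinatorial type of the star of $e$, together with its ordered partition and its weights. The number of types is finite and independent of $c$, $r$ and $\nu$. Hence the restrictions of $s''$ to dual cells come from a fixed finite list. It follows that $s''$ is uniformly bi-Lipschitz.

Put $\rho=2^{-r}\rho_0$, for a small constant $\rho_0$ depending only on the grid of $M$. On every $\rho$-ball meeting the support of $s''$, the complexity of $s''(Y')$ is bounded independently of $c$ and $r$. The same is true of $K$ on every $\rho$-ball, and this defines $c_0$. On the other $\rho$-balls we have $s''(Y')=Y'$.

\medskip
Step 3. Put $s=s''\circ s'$. Then $s(Y)=Y''$ on $\St^2(U')$. Define $\hat Y$ by taking the preimages of the regions of $K$ meeting $U$ as new regions, listed last and in the order of $K$. Each old region is replaced by the closure of what remains of it.

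Near the new regions, $\hat Y$ is obtained by uniting lifted dual cells of $K$. So it is simple by Lemma \ref{lem:simple}. Adjacent lifted cells have different images in $M$, so no wall is lost, and $W(\hat Y)\supset s(W(Y))$.

Statements 1 and 2 hold by construction. The new walls are walls of $\pi^{-1}(K)$, so statement 3 follows from the bounds in Steps 1 and 2, with $\Phi$ independent of $c$ and $r$. Statement 4 holds because every choice was made as a function of the local data in $M$.
\end{proof}

\end{document}
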